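\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,mdframed,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\setlist{itemsep=3pt,topsep=5pt}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\In}{\mathsf{in}}
\newcommand{\Out}{\mathsf{out}}
\newcommand{\Buy}{\mathsf{buy}}
\newcommand{\Done}{\mathsf{done}}

\title{A Polynomial-Time Approximation Scheme for\\
Directed Feedback Vertex Set on Planar Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that \textsc{Directed Feedback Vertex Set} has a polynomial-time
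approximation scheme on planar digraphs, even with arbitrary nonnegative
vertex weights. For every $\eps>0$, a deterministic algorithm finds a solution
of weight at most $1+\eps$ times the optimum in time $n^{O(1/\eps^4)}$. The
best ratio previously achieved in polynomial time was $2.4$, with or without
weights. Deleting a directed feedback vertex set can leave a graph of
arbitrarily large treewidth, which defeats the methods used for the undirected
problem. We bound the treewidth of a different object: a formal derivation of
the statement that the solution is feasible. We prove that some near-optimal
solution has a derivation of treewidth $O(1/\eps^4)$ in a rule system of
polynomial size. Dynamic programming then finds a derivation that is at least
as cheap.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

A feedback vertex set of a graph is a set of vertices that meets every cycle.
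\textsc{Feedback Vertex Set} (\textsc{FVS}) asks for such a set of minimum
weight in an undirected graph. \textsc{Directed Feedback Vertex Set}
(\textsc{DFVS}) asks the same for the directed cycles of a digraph. Both
problems are NP-hard on planar inputs, but much more is known about
approximating the first than the second.

\textsc{FVS} has a $2$-approximation on all graphs~\cite{BBF99}. On planar
graphs it has a polynomial-time approximation scheme (PTAS). For unit weights
this follows, for instance, from bidimensionality~\cite{DH05}. The weighted
case was settled by Cohen-Addad, Colin de Verdi\`ere, Klein, Mathieu, and
Meierfrankenfeld~\cite{CCKMM16}.

For \textsc{DFVS} on general digraphs, the best known ratio is
$O(\log n\log\log n)$~\cite{Sey95,ENSS98}. Every constant ratio is ruled out
under the Unique Games Conjecture (see~\cite{GL16}), and a recent preprint
obtains the same conclusion from $\mathrm P\ne\mathrm{NP}$~\cite{OAI26}.

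Planar digraphs behave better. The arc-deletion version is solvable in
polynomial time, by planar duality and the algorithmic form of the
Lucchesi--Younger theorem~\cite{LY78}. For vertex deletion, Goemans and
Williamson~\cite{GW98} gave a primal-dual $3$-approximation, and Berman and
Yaroslavtsev~\cite{BY12} improved the ratio to $2.4$. (A ratio below $3$ is
also claimed in~\cite{GW98}; see~\cite{BY12} for a correction.)
Sun~\cite{Sun24} obtained a constant ratio on every fixed surface. In
parameterized complexity, Sheng and Xiao~\cite{SX26} recently found a
polynomial kernel for planar digraphs, and Lokshtanov, Saurabh, and
Xue~\cite{LSX26} found single-exponential algorithms. The latter work shows
that the problem is polynomial once it is known which vertices with
interleaved incoming and outgoing arcs are deleted.

These results leave open how close to the optimum one can get in polynomial
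time. The lack of a PTAS is pointed out, for example, by G\"oke, Koenemann,
Mnich, and Sun~\cite{GKMS21}. The schemes for \textsc{FVS} cited above rely on
the fact that deleting a solution leaves a forest. In the directed problem it
leaves an acyclic digraph, which may be a large grid.

\paragraph{Our results.}
We answer this question, for arbitrary weights.

\begin{theorem}[main theorem]\label{thm:main}
There is a deterministic algorithm that, given $\eps\in(0,1]$ and a planar
digraph on $n$ vertices with nonnegative rational vertex weights, computes a
directed feedback vertex set of weight at most $1+\eps$ times the optimum. Its
running time is
\[
    n^{O(1/\eps^4)},
\]
up to a factor polynomial in the encoding length of the weights.
\end{theorem}

A fully polynomial scheme is impossible unless $\mathrm P=\mathrm{NP}$, because
replacing edges by directed $2$-cycles reduces unweighted planar
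\textsc{Vertex Cover} to our problem. We now outline the proof.

\paragraph{Feasibility in the dual.}
A vertex set is a solution exactly when the dual digraph becomes strongly
connected after all faces around each chosen vertex are joined to one another.
We start from a constant-factor solution $X$ and call its vertices
\emph{terminals}. To certify another solution, it is enough to show for every
terminal that it is deleted, or that all faces around it can reach, and be
reached from, a fixed root. We may give up on terminals of small total weight
by simply deleting them.

\paragraph{Spokes.}
After deleting a set of small weight, we split the digraph into parts in which
the terminals can exchange flow with the outer face at constant congestion.
From these flows we select noncrossing directed paths, called \emph{spokes},
from the outer face to the terminals. We do not know an optimal solution, but
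an averaging argument shows that it meets most spokes only a bounded number of
times.

Cut the plane along these spokes, and take a minimal strongly connected
subgraph of the augmented dual that contains all faces along them. We show
that every face of this subgraph is close to a spoke. Hence the subgraph has
small treewidth once it has been cut open.

\paragraph{Passing information across a spoke.}
The difficulty is that arbitrarily many dual paths may cross one spoke, and
gluing them back together can create a large grid. We therefore use statements
of the form ``\emph{every} face on the right of this subpath of the spoke
reaches the root''. Such a statement is proved on the right side, one face at a
time. It can then be used by all paths that arrive from the left, wherever they
arrive. Grouping faces in this way can make the argument circular. We prove
that a bounded number of suitably chosen subpaths per spoke avoids all
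circularity.

\paragraph{The algorithm.}
There are only polynomially many statements of this kind. The preceding
arguments give a near-optimal solution whose feasibility has a derivation of
bounded treewidth from such statements. The algorithm searches for a cheap
derivation of bounded treewidth. This search makes no use of the embedding,
since every derivation certifies a feasible solution.

\paragraph{Related techniques.}
The dual formulation is the vertex version of classical cycle--cut duality, and
is also used in~\cite{SX26}. Our first step plays the role of Baker's
layering~\cite{Bak94}. Cutting off innermost regions whose boundary is cheap
compared with their contents is a familiar idea; compare~\cite{FKM15}. Dynamic
programming over solutions of small treewidth, in an input of large treewidth,
was used by Feldmann and Marx~\cite{FM16}. Visiting the terminals in a known
planar order appears in~\cite{EMV87,KM14}. Minimal strongly connected planar
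subgraphs were studied in~\cite{CFHM20}, with bounds that depend on the number
of terminals. The ordering argument in Lemma~\ref{lem:blocks} adapts the
classical proof that disjoint segments in the plane have an acyclic
above--below relation~\cite{GY80}. For undirected planar metrics,
Le~\cite{Le26} recently gave embeddings into graphs of logarithmic treewidth;
our proof does not use metric embeddings.

\paragraph{Organization.}
Section~\ref{sec:prelims} sets up notation, and Section~\ref{sec:tools} proves
the facts about plane digraphs that we need. Section~\ref{sec:derivations}
introduces derivations and shows that a cheap one of small treewidth exists.
Section~\ref{sec:scheme} gives the approximation scheme. We close with open
problems in Section~\ref{sec:conclusion}.

\section{Preliminaries}
\label{sec:prelims}

\paragraph{Digraphs and the problem.}
A set $S\subseteq V(D)$ is a \emph{DFVS} of a digraph $D$ if $D-S$ has no
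directed cycle. For vertex weights $w$, we write $w(S)=\sum_{v\in S}w(v)$ and
let $\opt_w(D)$ be the least weight of a DFVS. We take all vertices with loops
into the solution and discard repeated copies of arcs. Thus the input is
loopless and has $O(n)$ arcs. Paths do not repeat vertices. For
$A\subseteq V(D)$, the sets $N^-_D(A)$ and $N^+_D(A)$ consist of the
in-neighbors and the out-neighbors of $A$ outside $A$. An
\emph{in-arborescence} is a rooted tree with all arcs directed towards the
root, and an \emph{out-arborescence} is its reverse.

\begin{fact}[\cite{GW98,BY12}]\label{fact:gw}
In a vertex-weighted planar digraph, a DFVS of weight at most three times the
optimum can be computed in polynomial time.
\end{fact}

\paragraph{Embeddings.}
We fix a plane drawing of the input, and subgraphs inherit this drawing. For a
plane digraph $H$, let $\partial H$ be the set of vertices incident with its
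unbounded face. Every arc has a \emph{left face} and a \emph{right face}. A
\emph{corner} of a vertex is the sector between two consecutive incident arcs,
and $F(v)$ denotes the set of faces incident with $v$. We picture each vertex
$v$ as a small closed disc $\Delta_v$ and each arc as a thin band. The boundary
of $\Delta_v$ is the \emph{ring} of $v$.

\paragraph{Treewidth.}
The treewidth of a digraph is that of its underlying graph. We use two standard
ways of bounding it.

\begin{fact}\label{fact:depth}
Let $J$ be a plane graph. If every face of $J$ can be joined to one fixed face
by a curve that meets $J$ in at most $d$ points, then $\tw(J)\le 3d+2$.
\end{fact}

Indeed, consecutive faces on such a curve share a vertex. So $J$ is
$(d+1)$-outerplanar with respect to the fixed face, and $k$-outerplanar graphs
have treewidth at most $3k-1$~\cite{Bod98}.

\begin{observation}\label{obs:model}
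Suppose each vertex $z$ of a graph $\Pi$ is assigned a nonempty connected
subgraph $B_z$ of a graph $J$. Suppose that $B_z$ and $B_{z'}$ intersect or are
joined by an edge whenever $zz'\in E(\Pi)$, and that each vertex of $J$ lies in
at most $c$ of these subgraphs. Then $\tw(\Pi)<c\,(\tw(J)+1)$.
\end{observation}

To see this, replace each bag of a tree decomposition of $J$ by the set of all
$z$ for which $B_z$ meets the bag.

\section{Structural tools}
\label{sec:tools}

This section has four independent parts. Subsection~\ref{sec:dual} translates
feasibility into strong connectivity. Subsection~\ref{sec:linked} splits the
input into parts that are well connected to their outer faces.
Subsection~\ref{sec:minimal} describes the faces of minimal strongly connected
subgraphs. Subsection~\ref{sec:blocks} shows how to group the points where
curves cross a tree.

\subsection{The augmented dual}
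\label{sec:dual}

In this subsection, $H$ is a weakly connected loopless plane digraph with at
least one arc. For $S\subseteq V(H)$ we define a plane digraph $G_S$, whose
vertices we call \emph{nodes}. Its nodes are the faces of $H$, each drawn as a
point in the face, and the vertices of $S$, each drawn as its disc. It has two
kinds of arcs.
\begin{itemize}
\item For each arc $e$ of $H$, the \emph{dual arc} $e^*$ goes from the left
face of $e$ to the right face of $e$. It crosses the band of $e$ once and meets
no other band or disc.
\item For each corner of a vertex $v\in S$, lying in a face $f$, there are two
opposite \emph{corner arcs} between $f$ and $v$. They are drawn side by side in
$f$ and reach the ring of $v$ at that corner.
\end{itemize}
We fix a drawing of $G=G_{V(H)}$ and regard each $G_S$ as a subgraph of it.

\begin{lemma}\label{lem:dual}
Let $S\subseteq V(H)$.
\begin{enumerate}[label=(\alph*)]
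\item If $S$ is a DFVS of $H$, then $G_S$ is strongly connected.
\item If $F(v)$ lies in one strongly connected component of $G_S$, then no
directed cycle of $H-S$ contains $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Each node of $S$ is joined to a face in both directions, so it suffices to
consider faces. Let $U$ be the set of faces reachable from some face, and
suppose that $U$ misses a face. Let $E_U$ be the set of arcs of $H$ with a face
of $U$ on exactly one side. This set is nonempty, and each of its arcs has $U$
on the right. Hence the arcs of $E_U$ are alternately incoming and outgoing
around every vertex, and so they contain a directed cycle. For $v\in S$, the
set $F(v)$ is contained in $U$ or disjoint from $U$. Thus the cycle avoids $S$,
a contradiction.

(b) A directed cycle of $H-S$ divides the plane into two sides. Every arc of
$G_S$ between the sides goes from the left side to the right side. A vertex of
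the cycle is incident with faces on both sides.
\end{proof}

\begin{lemma}\label{lem:winding}
Let $S$ be a DFVS of $H$, and let $\Gamma$ be a closed directed walk in $H$
that makes at most $m$ visits to vertices of $S$. Then every directed path of
$G_S$ contains the duals of at most $2m$ arcs of $\Gamma$.
\end{lemma}
\begin{proof}
Let $\omega(f)$ be the clockwise winding number of $\Gamma$ around the face
$f$. Along a dual arc $e^*$, the value of $\omega$ increases by the number of
times $\Gamma$ uses $e$. If $\Gamma$ visits $v$ exactly $m_v$ times, then the
increases of $\omega$ in one turn around $v$ sum to $m_v$. So the values of
$\omega$ on $F(v)$ differ by at most $m_v$.

Consider a directed path of $G_S$ that contains $k$ duals of arcs of $\Gamma$.
We may assume that it starts at a face $f$ and ends at a face $g$. It uses each
node of $S$ at most once, so $\omega(g)-\omega(f)\ge k-m$. By
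Lemma~\ref{lem:dual}(a), there is also a path from $g$ to $f$, which gives
$\omega(f)-\omega(g)\ge -m$. Adding the inequalities yields $k\le 2m$.
\end{proof}

\subsection{Linked parts}
\label{sec:linked}

Let $D$ be a plane digraph with positive integer weights $w$. Fix a set
$X\subseteq V(D)$ and a positive integer $K$. We call an induced subgraph $H$
of $D$ \emph{linked} if both $H$ and its reverse contain a multiset of directed
paths with the following properties:
\begin{itemize}
\item each path starts in $\partial H$ and ends in $X\cap V(H)$;
\item exactly $w(v)$ paths end at each $v\in X\cap V(H)$;
\item each vertex $u$ lies on at most $(K+1)w(u)$ paths.
\end{itemize}
Paths consisting of one vertex are allowed. Two maximum-flow computations
decide whether $H$ is linked.

\begin{lemma}\label{lem:linked}
In polynomial time one can compute a set $Z\subseteq V(D)$ with
$w(Z)\le w(X)/K$ and a partition of $V(D)\setminus Z$ such that each part
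induces a linked subgraph and each directed cycle of $D-Z$ lies within one
part.
\end{lemma}
\begin{proof}
Let $H$ be a nonempty induced subgraph of $D$. Call a nonempty set
$A\subseteq V(H)$ \emph{detachable} if
\begin{enumerate}[label=(\roman*)]
\item every vertex of $A$ with a neighbor in $V(H)\setminus A$ belongs to
$\partial(H[A])$, and
\item one of $N^-_H(A)$ and $N^+_H(A)$ has weight at most $w(X\cap A)/K$.
\end{enumerate}
The set $V(H)$ is detachable. We claim that if $A$ is detachable and $H'=H[A]$
is not linked, then we can find a smaller detachable set.

By symmetry, assume that the required paths do not exist in $H'$ itself. The
max-flow min-cut theorem gives a set $Z_0\subseteq A$ with
\[
    (K+1)\,w(Z_0)<w\bigl((X\cap A)\setminus R\bigr),
\]
where $R$ is the set of vertices reachable from $\partial H'\setminus Z_0$ in
$H'-Z_0$. Put
\[
    Z_1=(\partial H'\setminus R)\cup N^+_{H'}(R),
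    \qquad A'=A\setminus(R\cup Z_1).
\]
Then $Z_1\subseteq Z_0$, so $(K+1)w(Z_1)<w(Z_1)+w(X\cap A')$. In particular
$A'$ is nonempty and $w(Z_1)<w(X\cap A')/K$. The set $A'$ avoids $\partial H'$.
Hence it is a proper subset of $A$, and by (i) it has no neighbors outside $A$.
It follows that $N^-_H(A')\subseteq Z_1$, which gives (ii) for $A'$. Every
vertex of $R\cup Z_1$ is joined to $\partial H'$ by a path that avoids $A'$,
and therefore lies in the unbounded face of $H[A']$. This gives (i) for $A'$
and proves the claim.

Now start with $H=D$ and $Z=\emptyset$. Apply the claim repeatedly to find a
detachable set $A$ for which $H[A]$ is linked. Make $A$ a part, add the
neighborhood given by (ii) to $Z$, and delete both sets from $H$. Repeat until
$H$ is empty. In each round, a directed cycle of $H$ that meets $A$ and avoids
that neighborhood lies within $A$. Since the parts are disjoint,
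$w(Z)\le w(X)/K$.
\end{proof}

\subsection{Minimal strongly connected subgraphs}
\label{sec:minimal}

\begin{lemma}\label{lem:minimal}
Let $M$ be a strongly connected plane digraph and let $R$ be a set of at least
two of its nodes. Suppose that no proper subgraph of $M$ containing $R$ is
strongly connected. Then, for every face $\Phi$ of $M$, there is a simple
closed curve through $\Phi$ that has nodes of $R$ on both sides and meets $M$
in exactly two points, both interior to arcs.
\end{lemma}
\begin{proof}
Suppress every node outside $R$ that has in-degree and out-degree one. This
preserves the hypotheses and the drawing, so we assume that there is no such
node.

Let $M^*$ be the directed dual of $M$. It is acyclic, because a directed cycle
of $M^*$ would give a cut of $M$ with all arcs in the same direction. Fix a
topological order of $M^*$. If $\Phi$ has an out-neighbor in $M^*$, let $\Psi$
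be the earliest one. Otherwise let $\Psi$ be the latest in-neighbor. In either
case, every directed path of $M^*$ between $\Phi$ and $\Psi$ is a single arc.
Let $e$ be an arc of $M$ whose dual joins $\Phi$ and $\Psi$.

By minimality, $M-e$ is not strongly connected. So $e$ is the only arc leaving
some node set $U$. Take the duals of all arcs with exactly one end in $U$, and
reverse $e^*$. Each face boundary crosses this cut equally often in the two
directions, so the resulting digraph has equal in-degree and out-degree at
every node. Hence the reversed arc lies on a directed cycle. In other words,
$M^*-e^*$ contains a directed path from the tail of $e^*$ to its head. By the
choice of $\Psi$, this path is the dual of a single arc $e'\ne e$.

The duals of $e$ and $e'$ form a simple closed curve through $\Phi$. Each side
of it contains nodes of $M$, is entered by one of $e,e'$, and is left by the
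other. Suppose that one side contains no node of $R$. A path between nodes of
$R$ can use that side only to get from the entering arc to the leaving arc. By
minimality, the part of $M$ on that side is a single path. Its nodes have
in-degree and out-degree one in $M$, a contradiction.
\end{proof}

\subsection{Curves crossing a tree}
\label{sec:blocks}

Let $T$ be a plane in-arborescence or out-arborescence. A simple oriented curve
is a \emph{transversal} of $T$ if it meets $T$ only in nonroot nodes, called
its \emph{crossings}, these are interior points of the curve, and at each
crossing all incoming arcs arrive from the left of the curve and all outgoing
arcs leave to the right. A \emph{block} is a nonempty set of consecutive
crossings of one transversal. In the next lemma, a loop counts as a directed
cycle.

\begin{lemma}\label{lem:blocks}
Consider a finite family of pairwise disjoint transversals of $T$. Suppose that
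each directed path of $T$ contains at most $t$ crossings of any one
transversal. Then the crossings of each transversal can be partitioned into at
most $2t$ blocks, so that identifying every block into a single node turns $T$
into an acyclic digraph.
\end{lemma}
\begin{proof}
By reversing all arcs and all transversals if necessary, we may assume that $T$
is an in-arborescence. Let $N$ be a thin neighborhood of $T$, which is a disc.
Order its boundary clockwise, starting from a point next to the root.

At a crossing $c$, the transversal enters $N$ at a point $a(c)$ and leaves it
at a point $b(c)$. This cuts $N$ in two. The root is in the right part, and the
proper descendants of $c$ are in the left part. Consequently $a(c)<b(c)$. The
intervals $I(c)=[a(c),b(c)]$ are pairwise nested or disjoint, and
$I(c)\subsetneq I(c')$ exactly when $c'$ is a proper ancestor of $c$.

If $c'$ follows $c$ on a transversal, we call the pair $(b(c),a(c'))$ the
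\emph{chord} from $c$ to $c'$. Chords are realized by disjoint curves outside
$N$, so the endpoints of two chords never interleave. A chord is \emph{forward}
if $b(c)<a(c')$, and \emph{backward} otherwise. We obtain the blocks by cutting
every transversal at its backward chords.

\emph{Number of blocks.} Let $c_1,\dots,c_s$ be the crossings of one
transversal, and ignore the other transversals. Suppose that $1<i<s$ and that
$I(c_i)$ contains no other interval. Delete $c_i$ and replace its two chords by
$(x,y)$, where $x=b(c_{i-1})$ and $y=a(c_{i+1})$. Any other chord has $x$,
$a(c_i)$, $b(c_i)$, and $y$ on the same side, so there is still no
interleaving. The number of backward chords does not change, as the following
cases show.
\begin{itemize}
\item If $x$ precedes $I(c_i)$ and $y$ follows it, all three chords are
forward.
\item If $y$ precedes $I(c_i)$ and $x$ follows it, the two old chords
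interleave. So this case does not occur.
\item If $x$ and $y$ are on the same side of $I(c_i)$, exactly one old chord is
backward. The old chords do not interleave, which forces $y<x$. So the new
chord is backward.
\end{itemize}
When no further deletion is possible, every remaining interval contains
$I(c_1)$ or $I(c_s)$. At most $t$ intervals contain a given one. Thus at most
$2t$ crossings remain, and there are at most $2t-1$ backward chords.

\emph{Acyclicity.} Consider any nonempty collection of blocks, with their
crossings and the chords inside them. All these chords are forward. Let
$d_1,\dots,d_q$ be the crossings whose intervals are inclusion-maximal in the
collection, listed in increasing order. We claim that some block consists only
of such crossings.

No chord ends at $d_1$ and no chord starts at $d_q$. Let $j$ be the smallest
index such that no chord starts at $d_j$. Let $i\le j$ be the largest index
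such that no chord ends at $d_i$. For $i\le \ell<j$, there are chords
$(b(d_\ell),y)$ and $(x,a(d_{\ell+1}))$. No endpoint lies between $b(d_\ell)$
and $a(d_{\ell+1})$. If the two chords were different, we would therefore have
\[
    x<b(d_\ell)<a(d_{\ell+1})<y,
\]
and they would interleave. So they are the same chord, from $d_\ell$ to
$d_{\ell+1}$. Hence $\{d_i,\dots,d_j\}$ is a block, as claimed.

Starting with all blocks, repeatedly remove a block given by the claim. If a
crossing $c'$ is a proper ancestor of a crossing $c$, then the block of $c'$ is
removed strictly before the block of $c$. Therefore the identification creates
no directed cycle.
\end{proof}

\section{Derivations of small treewidth}
\label{sec:derivations}

A \emph{rule system} consists of a finite set of \emph{statements}, each with a
nonnegative integer cost, and a set of \emph{rules}. A rule has one statement
as its conclusion and at most three statements as its premises.

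A \emph{derivation} is a finite acyclic digraph whose vertices, called
\emph{steps}, are labeled by statements. Each step has at most three
in-neighbors and must be \emph{justified}: its label is the conclusion of a
rule whose premises all occur among the labels of its in-neighbors. It is a
derivation \emph{of} $g$ if some step has label $g$. Different steps may have
the same label. The \emph{cost} of a derivation is the sum, over all steps, of
the cost of the label. Thus a step is paid for once, however often it is used.

\subsection{Finding a cheap derivation}

\begin{lemma}\label{lem:dp}
There is an algorithm that takes a rule system with $N\ge2$ statements, a
statement $g$, and an integer $\tau\ge1$, and either fails or returns the set
of labels of a derivation of $g$. If $g$ has a derivation of treewidth at most
$\tau$ and cost $C$, then the algorithm succeeds and its derivation has cost at
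most $C$. The running time is $N^{O(\tau)}$ times a polynomial in the encoding
length of the costs.
\end{lemma}
\begin{proof}
A \emph{fragment} is a linearly ordered set of labeled steps, with all arcs
directed forward, in which at most $4(\tau+1)$ steps are designated as
\emph{boundary} steps. Each step is either \emph{closed}, in which case it is
justified, or \emph{open}, in which case it has no in-neighbors. Only boundary
steps may be open. The \emph{type} of a fragment lists the labels of its
boundary steps in order and records which are open. There are $N^{O(\tau)}$
types. The cost of a fragment is the cost of its nonboundary steps.

We build fragments from the empty fragment by four operations.
\begin{enumerate}
\item Insert an open boundary step at any position in the order.
\item Close an open step by adding arcs to it from at most three earlier
boundary steps that justify it.
\item Remove a closed step from the boundary.
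\item Take disjoint copies of two fragments that have the same sequence of
boundary labels, with no position closed in both, and identify corresponding
boundary steps.
\end{enumerate}
In the last operation the two orders agree on the shared steps, so they have a
common extension. In each operation, the types that can result depend only on
the types of the operands. The cost of the result is the sum of the costs of
the operands, plus the cost of the removed step in the third operation.

For each type we store the least cost found so far, together with the label set
of a fragment that attains it. In each round we try all operations on all
stored types. Since costs are nonnegative, a cheapest expression for a type
need not repeat a type on any root-to-leaf path. Hence the table is optimal
after as many rounds as there are types. We return the entry, if any, for the
type with a single boundary step, closed and labeled $g$. A fragment of this
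type is a derivation of $g$.

Now take a derivation of $g$ with a tree decomposition of width at most $\tau$.
Add to each bag the in-neighbors of its steps. This gives a tree decomposition
with bags of size at most $4(\tau+1)$, in which each step occurs in a bag
together with all its in-neighbors. Fix a topological order of the derivation,
and root the decomposition at a bag that contains a step labeled $g$. Process
the bags from the leaves upwards, closing each step in one bag that contains it
and its in-neighbors. This builds the derivation by the four operations, so the
returned entry is at least as cheap.
\end{proof}

\subsection{Rules for feedback vertex sets}
\label{sec:rules}

For the rest of this section, $H$ is a weakly connected loopless plane digraph
with a \emph{root} $r$ and positive integer weights $w$ on the other vertices.
We are given a nonempty set $X\subseteq V(H)\setminus\{r\}$ of
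\emph{terminals} that is a DFVS of $H-r$. The digraphs $G$ and $G_S$ are as in
Subsection~\ref{sec:dual}.

A \emph{spoke} for a terminal $v$ is a simple curve from the ring of $r$ to the
ring of $v$ that runs through the bands and the intermediate discs of a
directed path from $r$ to $v$. It crosses the dual of each arc of this path
once. A \emph{spoke system} consists of pairwise disjoint spokes
$\gamma_1,\dots,\gamma_p$, one for each terminal, numbered in the cyclic order
of their starting points. We write $v_i$ for the terminal of $\gamma_i$ and
$P_i$ for its path. The paths $P_i$ may share vertices and arcs.

Fix a spoke system. Let $\mathcal A$ be the family of the following sets of
nodes of $G$:
\begin{itemize}
\item all singletons;
\item for each subpath of each $P_i$, the set of left faces of its arcs and the
set of right faces of its arcs;
\item for each sequence of consecutive corners of a terminal, the set of faces
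in which they lie.
\end{itemize}
The statements are $\Buy(v)$ for $v\in V(H)\setminus\{r\}$, $\In(A)$ and
$\Out(A)$ for $A\in\mathcal A$, and $\Done(i)$ for $0\le i\le p$. The cost of
$\Buy(v)$ is $w(v)$, and all other statements cost zero. The number of
statements is polynomial in the size of $H$. The rules are as follows, with
premises on the left.

\begin{mdframed}[linewidth=.5pt,innertopmargin=8pt,innerbottommargin=8pt]
\begin{enumerate}[label=(R\arabic*)]
\item $\Buy(v)$, $\In(\{r\})$, $\Out(\{r\})$, and $\Done(0)$ need no premises.
\item $\In(A'),\ \In(A'')\ \Rightarrow\ \In(A)$, whenever
$A\subseteq A'\cup A''$. Here $A'=A''$ is allowed.
\item For each arc $(x,y)$ of $G$ and each $A\in\mathcal A$ containing $y$:

$\In(A)\ \Rightarrow\ \In(\{x\})$, if $x$ is a face;

$\In(A),\ \Buy(x)\ \Rightarrow\ \In(\{x\})$, if $x$ is a vertex other than $r$.
\item The rules (R2) and (R3) with $\Out$ in place of $\In$ and the arcs of $G$
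reversed.
\item For $1\le i\le p$:

$\Done(i-1),\ \Buy(v_i)\ \Rightarrow\ \Done(i)$;

$\Done(i-1),\ \In(F(v_i)),\ \Out(F(v_i))\ \Rightarrow\ \Done(i)$.
\end{enumerate}
\end{mdframed}

\begin{lemma}\label{lem:sound}
Given a derivation of $\Done(p)$, let $S$ be the set of vertices $v$ for which
$\Buy(v)$ is a label. Then $S$ is a DFVS of $H-r$, and $w(S)$ is at most the
cost of the derivation.
\end{lemma}
\begin{proof}
Let $S'=S\cup\{r\}$. By induction along the derivation, if $\In(A)$ is a label,
then every element of $A$ is a node of $G_{S'}$ that can reach $r$ in $G_{S'}$.
Likewise, if $\Out(A)$ is a label, then every element of $A$ is reachable from
$r$ in $G_{S'}$. By (R5) and Lemma~\ref{lem:dual}(b), no terminal lies on a
directed cycle of $H-S'$. Every directed cycle of $H-r$ contains a terminal, so
$H-S'$ is acyclic. The bound on $w(S)$ follows from the definition of cost.
\end{proof}

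\subsection{Existence of a cheap derivation}

The following lemma is the core of the proof.

\begin{lemma}\label{lem:exists}
Let $Y$ be a DFVS of $H-r$ and let $h\ge1$ be an integer. Call a terminal $v_i$
\emph{good} if $H$ has a directed path $Q_i$ from $v_i$ to $r$ such that
\[
    |V(P_i)\cap(X\cup Y)|+|V(Q_i)\cap Y|\le h,
\]
and let $B$ be the set of the other terminals. Then $\Done(p)$ has a derivation
of cost at most $w(Y)+w(B)$ and treewidth at most $c_0h^2$, where $c_0$ is an
absolute integer constant.
\end{lemma}
\begin{proof}
If no terminal is good, we buy all terminals and use the first rule of (R5).
This derivation is a tree. So assume that some terminal is good. Call a spoke
\emph{good} if its terminal is good, and call a dual arc \emph{crossed} if a
good spoke crosses it.

\medskip\noindent\textbf{Two trees and their blocks.}
Let $R$ consist of $r$, both ends of every crossed arc, and all faces incident
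with good terminals. By Lemma~\ref{lem:dual}(a), $G_{Y\cup\{r\}}$ is strongly
connected. Let $M$ be an inclusion-minimal strongly connected subgraph of it
that contains $R$.

Add all crossed arcs to $M$, and subdivide each of them at every point where a
good spoke crosses it. We call the new nodes \emph{crossings}. For a crossing
$c$, let $f^-(c)$ and $f^+(c)$ be the tail and the head of the dual arc on
which it lies. These faces belong to $M$, so the resulting digraph is strongly
connected. Choose in it a spanning in-arborescence $T_{\In}$ and a spanning
out-arborescence $T_{\Out}$, both rooted at $r$.

From each good spoke, remove its parts in the discs of the vertices that belong
to $M$, and slightly shorten the remaining pieces at both ends. Since $P_i$
contains at most $h$ vertices of $Y$, this leaves at most $h+1$ pieces per
spoke. The pieces are pairwise disjoint, and each is a transversal of both
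trees.

For a good terminal $v_i$, the closed walk formed by $P_i$ and $Q_i$ makes at
most $h+1$ visits to $Y\cup\{r\}$. A path between a node and the root in either
tree is a subdivided path of $G_{Y\cup\{r\}}$, together with at most one part
of a crossed arc. By Lemma~\ref{lem:winding}, it contains at most $2h+3$
crossings of $\gamma_i$. We apply Lemma~\ref{lem:blocks} to each tree with
$t=2h+3$. This partitions the crossings into \emph{in-blocks} for $T_{\In}$
and, separately, into \emph{out-blocks} for $T_{\Out}$. Each good spoke has
$O(h^2)$ blocks of each kind.

\medskip\noindent\textbf{The derivation.}
Create one step labeled $\Buy(y)$ for each $y\in Y\cap V(M)$. For each node $x$
of $M$, create a step $\rho(x)$ labeled $\In(\{x\})$. For each in-block
$c_1,\dots,c_s$, listed along its spoke, create steps
$\sigma(c_1),\dots,\sigma(c_s)$, where $\sigma(c_j)$ has label
\[
    \In\bigl(\{f^+(c_1),\dots,f^+(c_j)\}\bigr).
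\]
For every crossing $c$ of this block, let $\rho(c)$ denote the last step
$\sigma(c_s)$.

Write $\pi(z)$ for the parent of $z$ in $T_{\In}$. If the tree arc from $z$ to
$\pi(z)$ is all or part of an arc $(x,y)$ of $G$, then the set in the label of
$\rho(\pi(z))$ contains $y$. Hence the steps can be justified as follows.
\begin{itemize}
\item The step $\rho(r)$ needs no premise.
\item For another node $x$ of $M$, the step $\rho(x)$ follows by (R3) from
$\rho(\pi(x))$, together with the step $\Buy(x)$ if $x$ is a vertex.
\item The step $\sigma(c_j)$ follows by (R2) from $\rho(\pi(c_j))$, together
with $\sigma(c_{j-1})$ if $j>1$.
\end{itemize}
These dependencies are acyclic. Indeed, the steps of a block form a directed
path. If we contract these paths and omit the $\Buy$ steps, which are sources,
we obtain the reverse of the acyclic digraph of Lemma~\ref{lem:blocks}.

We create $\Out$ steps in the same way from $T_{\Out}$, the out-blocks, and the
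faces $f^-(c)$. They use the \emph{same} $\Buy$ steps.

Next let $v$ be a good terminal, and let $f_1,\dots,f_d$ be the faces at its
corners in cyclic order. For $j=1,\dots,d$, create a \emph{corner step} labeled
$\In(\{f_1,\dots,f_j\})$. It follows by (R2) from $\rho(f_j)$ and the previous
corner step, if there is one. The last corner step has label $\In(F(v))$. We do
the same for $\Out$.

Finally, create steps $\Done(0),\dots,\Done(p)$. If $v_i$ is good, then
$\Done(i)$ follows from $\Done(i-1)$ and the two last corner steps of $v_i$. If
$v_i\in B$, it follows from $\Done(i-1)$ and a new step $\Buy(v_i)$ that is
used nowhere else. This completes a derivation $\Pi$ of $\Done(p)$, of cost at
most $w(Y)+w(B)$. To bound its treewidth, we compare it with a plane graph.

\medskip\noindent\textbf{A plane graph.}
Let $J_0$ be the plane graph formed by
\begin{itemize}
\item the arcs of $M$ and the rings of the vertices that belong to $M$;
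\item the good spokes and the crossed arcs;
\item the rings and the corner arcs of the good terminals.
\end{itemize}
Its vertices are the endpoints and the intersection points of these curves.

We obtain $J$ from $J_0$ by widening each good spoke into a narrow
\emph{strip}, bounded by a left \emph{bank} and a right bank. Rings continue
across the strip, but crossed arcs are interrupted. Thus a crossing $c$ becomes
two vertices: $c^-$ on the left bank, where its incoming arc ends, and $c^+$ on
the right bank, where its outgoing arc starts. We add the edge $c^-c^+$ across
the strip only if $c$ is the last crossing of an in-block or of an out-block.
Let $s_i$ be the starting point of the left bank of $\gamma_i$ if $v_i$ is
good. If $v_i\in B$, let $s_i$ be a new vertex on the ring of $r$, placed at
the starting point of $\gamma_i$.

\medskip\noindent\textbf{The treewidth of $J$.}
We first show that every face of $J_0$ can be joined to a good spoke by a curve
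that meets $J_0$ in $O(1)$ points. Let $\Theta$ be the union of the good
spokes, the crossed arcs, the disc $\Delta_r$, and the discs and corner arcs of
the good terminals. This set is connected and contains every node of $R$. Also,
$J_0$ is contained in the union of $\Theta$ and the drawing of $M$.

From any point of $\Theta$, we can reach a good spoke while meeting $J_0$ in
$O(1)$ points. From a crossed arc, we walk alongside it to its nearest
crossing. Inside $\Delta_r$ or the disc of a good terminal, nothing but good
spokes is drawn, and some good spoke has an end on the ring; so we walk within
the disc until we meet one. From a corner arc of a good terminal, we first walk
alongside the arc and enter the disc.

Now start in any face of $J_0$. If it lies in the disc of a vertex of $M$, we
leave the disc by crossing its ring once. We are then in a face $\Phi$ of $M$.
Lemma~\ref{lem:minimal} gives a closed curve through $\Phi$ that meets $M$
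twice and separates two nodes of $R$. Since $\Theta$ is connected, this curve
meets $\Theta$. We walk within $\Phi$ to the curve and then along it, stopping
at the first point of $\Theta$. Before that point we meet $J_0$ at most twice.
From there we continue to a good spoke as above.

It follows that every face of $J$ can be joined to the inside of a strip by a
curve that meets $J$ in $O(1)$ points. We then follow the strip into
$\Delta_r$. On the way we cross $O(h)$ ring edges, because every ring in $J$
belongs to a vertex of $X\cup Y\cup\{r\}$. We also cross $O(h^2)$ edges
$c^-c^+$, and nothing else. The interior of $\Delta_r$ is a face of $J$, so
Fact~\ref{fact:depth} gives $\tw(J)=O(h^2)$.

\medskip\noindent\textbf{The treewidth of $\Pi$.}
We assign a connected subgraph of $J$ to each step.
\begin{itemize}
\item For a face $x$ in $M$, the step $\rho(x)$ receives the vertex $x$. For a
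vertex $y$ in $M$, the step $\rho(y)$ receives the ring of $y$, and so does the
shared step $\Buy(y)$ if $y\ne r$.
\item For an in-block $c_1,\dots,c_s$ and $j<s$, the step $\sigma(c_j)$
receives the part of the right bank from $c_j^+$ to $c_{j+1}^+$. The step
$\sigma(c_s)$ receives the edge $c_s^-c_s^+$ and the part of the left bank from
$c_1^-$ to $c_s^-$.
\item Each corner step of a good terminal $v_i$, except the last, receives the
part of the ring of $v_i$ from its corner to the next corner. The last one
receives the whole ring and the left bank of $\gamma_i$.
\item The $\Out$ steps are treated in the same way, with the two banks
exchanged for out-blocks.
\item For $1\le i<p$, the step $\Done(i)$ receives the part of the ring of $r$
from $s_i$ to $s_{i+1}$. The steps $\Done(0)$ and $\Done(p)$ receive $s_1$ and
$s_p$, respectively. For $v_i\in B$, the new step $\Buy(v_i)$ receives $s_i$.
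\end{itemize}

We check the conditions of Observation~\ref{obs:model}. For each crossing $c$,
the subgraph of $\sigma(c)$ contains $c^+$ and the subgraph of $\rho(c)$
contains $c^-$. Hence, for each dependency that comes from an arc of $T_{\In}$,
that arc is an edge of $J$ between the two subgraphs. The same holds for
$T_{\Out}$. A corner step is joined to the step of its face by a corner arc.
For all other dependencies, the two subgraphs intersect.

Each vertex of $J$ lies on at most one ring and at most one bank, and blocks of
the same kind are disjoint. So each vertex of $J$ lies in $O(1)$ of the
subgraphs. We conclude that $\tw(\Pi)=O(h^2)$.
\end{proof}

\section{The approximation scheme}
\label{sec:scheme}

It remains to choose spokes for which almost all terminals are good. We do this
with the flows of Lemma~\ref{lem:linked}.

Let $D'$ be a linked part that contains a vertex of $X$, and write
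$X'=X\cap V(D')$. Place a new vertex $r$ in the unbounded face of $D'$ and join
it by two opposite arcs to each vertex of $\partial D'$, keeping the drawing
plane. Let $H$ be the weakly connected component of $r$. We call $H$ the
\emph{rooted form} of $D'$. It contains all of $X'$, since $D'$ is linked. When
$X$ is a DFVS, the other components are therefore acyclic, and $H-r$ has the
same directed cycles as $D'$.

\begin{lemma}\label{lem:spokes}
In time polynomial in the size of the input and in $w(X')$, one can list at
most $w(X')$ spoke systems for $H$ with terminals $X'$, with the following
property. For every $W\subseteq V(H)\setminus\{r\}$, some listed system
satisfies
\[
    \sum_{i}w(v_i)\,|V(P_i)\cap W|\le (K+1)\,w(W).
\]
\end{lemma}
\begin{proof}
Since $D'$ is linked, $H$ has an integral flow from $r$ that delivers $w(v)$
units to each terminal $v$ and sends at most $(K+1)w(u)$ units into each vertex
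$u\ne r$. By canceling cycles, we may assume that its support is acyclic.

Draw in each band one strand for each unit of flow. At the ring of a vertex
$u\ne r$, there are at least as many incoming strands as outgoing ones. As long
as an outgoing strand is unmatched, choose an incoming and an outgoing strand
that are consecutive among the unmatched ones, and join them inside $\Delta_u$.
These connections can be drawn disjointly. We obtain $w(X')$ pairwise disjoint
spokes. Exactly $w(v)$ of them end at each terminal $v$, and at most
$(K+1)w(u)$ of their paths contain any vertex $u\ne r$.

Number the spokes of each terminal $v$ from $0$ to $w(v)-1$. For
$\theta\in[0,1)$, choose for every $v$ its spoke with number
$\lfloor\theta w(v)\rfloor$. The choice changes only at values
$\theta=j/w(v)$, so at most $w(X')$ systems arise, and we list them all. If
$\theta$ is uniformly random, each spoke of $v$ is chosen with probability
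$1/w(v)$. The expected value of the sum in the statement is then the total
number of vertices of $W$ on the paths of all $w(X')$ spokes, counted with
multiplicity. This is at most $(K+1)w(W)$.
\end{proof}

The following procedure takes a plane digraph $D$ with positive integer weights
$w$, a DFVS $X$ of $D$, and a positive integer $K$.

\begin{mdframed}[linewidth=.5pt,innertopmargin=8pt,innerbottommargin=8pt]
\noindent\textbf{Procedure} $\textsc{Improve}(D,w,X,K)$.
\begin{enumerate}[label=\arabic*.]
\item \textbf{Preprocessing.} Compute the set $Z$ and the linked parts of
Lemma~\ref{lem:linked}. Set $h=3K(K+1)$.
\item For each part $D'$ that contains a vertex of $X$:
\begin{enumerate}[label=(\alph*)]
\item Construct its rooted form $H$ and the spoke systems of
Lemma~\ref{lem:spokes}.
\item For each system, construct the rules of Subsection~\ref{sec:rules}. Run
the algorithm of Lemma~\ref{lem:dp} with $g=\Done(p)$ and $\tau=c_0h^2$. If it
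succeeds, record the set of vertices $v$ for which $\Buy(v)$ is a label.
\item Let $S_{D'}$ be a recorded set of minimum weight.
\end{enumerate}
\item Return the union of $Z$ and all sets $S_{D'}$.
\end{enumerate}
\end{mdframed}

\begin{theorem}\label{thm:improve}
$\textsc{Improve}(D,w,X,K)$ returns a DFVS of $D$ of weight at most
\[
    \opt_w(D)+\frac{2\,w(X)}{K}.
\]
It runs in time $n^{O(K^4)}$ times a polynomial in $w(X)$ and the encoding
length of $w$.
\end{theorem}
\begin{proof}
Fix a part $D'$ with $X'=X\cap V(D')\ne\emptyset$, and let $H$ be its rooted
form. Let $Y$ be a minimum-weight DFVS of $H-r$. Then
$w(Y)=\opt_w(D')\le w(X')$. By Lemma~\ref{lem:spokes} with $W=X'\cup Y$, some
listed system satisfies
\[
    \sum_i w(v_i)\,|V(P_i)\cap(X'\cup Y)|\le 2(K+1)\,w(X').
\]
Since $D'$ is linked, there are also $w(v_i)$ directed paths from each $v_i$ to
$r$, such that each vertex $u\ne r$ lies on at most $(K+1)w(u)$ of all these
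paths. Among the paths from $v_i$, let $Q_i$ be one with the fewest vertices of
$Y$. Then
\[
    \sum_i w(v_i)\,|V(Q_i)\cap Y|\le (K+1)\,w(Y)\le(K+1)\,w(X').
\]
Each terminal $v_i$ that is not good contributes more than $h\,w(v_i)$ to the
sum of the two left-hand sides. So the set $B$ of these terminals satisfies
\[
    w(B)\le\frac{3(K+1)\,w(X')}{h}=\frac{w(X')}{K}.
\]
By Lemmas~\ref{lem:exists} and~\ref{lem:dp}, the search succeeds for this
system and finds a derivation of cost at most $\opt_w(D')+w(X')/K$. By
Lemma~\ref{lem:sound}, every recorded set is a DFVS of $D'$, and $w(S_{D'})$ is
at most this bound.

Every directed cycle of $D-Z$ lies within one part, and that part meets $X$.
Hence the returned set is a DFVS of $D$. The parts are vertex-disjoint, so
their optima sum to at most $\opt_w(D)$. Adding $w(Z)\le w(X)/K$ gives the
claimed weight.

The procedure makes at most $w(X)$ calls to the algorithm of
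Lemma~\ref{lem:dp}. Each has $n^{O(1)}$ statements and $\tau=O(K^4)$. This
gives the running time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $w_0$ be the input weights. By Fact~\ref{fact:gw}, we can compute a DFVS
$X$ with $w_0(X)\le3\opt_{w_0}(D)$. If $w_0(X)=0$, we return $X$. Otherwise,
put
\[
    K=\Bigl\lceil\frac{15}{\eps}\Bigr\rceil,\qquad
    \mu=\frac{w_0(X)}{Kn},\qquad
    w(v)=\Bigl\lfloor\frac{w_0(v)}{\mu}\Bigr\rfloor+1.
\]
Then $w_0(v)\le\mu\,w(v)\le w_0(v)+\mu$ for every vertex $v$, and
$w(X)\le(K+1)n\le2Kn$. We return $S=\textsc{Improve}(D,w,X,K)$. By
Theorem~\ref{thm:improve}, the running time is as claimed, and
\begin{align*}
    w_0(S)\le\mu\,w(S)
    &\le\mu\opt_w(D)+\frac{2\mu\,w(X)}{K}
     \le\opt_{w_0}(D)+5\mu n\\
    &=\opt_{w_0}(D)+\frac{5\,w_0(X)}{K}
     \le(1+\eps)\opt_{w_0}(D).\qedhere
\end{align*}
\end{proof}

\section{Conclusion and open problems}
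\label{sec:conclusion}

We have shown that \textsc{DFVS} on vertex-weighted planar digraphs has a
deterministic PTAS. The algorithm never decomposes the input into pieces of
small treewidth. It relies on a near-optimal solution having a proof of
feasibility of small treewidth, once the proof may refer to all faces along a
subpath of a spoke at the same time. By subdividing arcs, the scheme also
handles instances in which both vertices and arcs can be deleted at given
costs.

We leave two questions open. The degree of our running time depends on $\eps$.
Is there a scheme that runs in time $f(\eps)\,n^{O(1)}$, at least for unit
weights? Also, does a PTAS exist on digraphs of bounded genus, or on digraphs
whose underlying graph excludes a fixed minor? Already on the torus, strong
connectivity of the augmented dual does not imply feasibility.

\end{document}
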